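\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ot}{\leftarrow}
\newcommand{\hx}{\hat x}
\newcommand{\wout}{w^{\mathrm{out}}}
\newcommand{\win}{w^{\mathrm{in}}}
\newcommand{\Ztot}{Z_{\mathrm{tot}}}

\begin{document}

\title{A Nearly Quartic Strongly Polynomial Algorithm\\ for Linear Exchange Markets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic strongly polynomial algorithm that computes an equilibrium of a linear Arrow--Debreu exchange market with $n$ agents and goods in $O(n^4\log^4 n)$ arithmetic operations. The previous bound, due to Garg and V\'egh, was $O(n^{10}\log^2 n)$ for markets with one good per agent. Our bound allows arbitrary endowments, and is within a factor $\log^3 n$ of Orlin's $O(n^4\log n)$ bound for the special case of Fisher markets.

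The algorithm reveals one best bang-per-buck edge at a time, using two subroutines that run in nearly cubic time. The first finds good starting prices by approximately solving a system with two variables per inequality. The second raises the prices while moving money, one unit at a time, across gaps in the sorted list of deficits. It works on a hierarchy of contracted networks, where each move takes polylogarithmic amortized time.
\end{abstract}

\section{Introduction}
In an exchange market, agents sell the goods they own and buy the goods they like, and prices have to make all these plans compatible. Arrow and Debreu \cite{AD} proved that such prices exist under general conditions. When the utilities are linear, an equilibrium is a circulation of money in a graph, and the problem has become a test case for extending network flow techniques beyond linear programming.

The best understood special case is the \emph{Fisher market}, in which budgets are given rather than earned. Orlin \cite{Orlin10} solved it in $O(n^4\log n)$ time. For exchange markets, the best strongly polynomial bound we know of is $O(n^{10}\log^2 n)$, due to Garg and V\'egh \cite{GV}. This paper closes the gap between these two bounds up to logarithmic factors.

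\paragraph{Strongly polynomial algorithms.}
We measure time by the number of additions, subtractions, multiplications, divisions and comparisons. An algorithm is \emph{strongly polynomial} if this number is bounded by a polynomial in the number of input entries, and all intermediate rationals have binary size polynomial in the size of the input \cite{GLS}. Rounding is not an elementary operation here. Strongly polynomial algorithms for general linear programming have been announced recently \cite{LP}; their exponents are large, and we do not use them.

\paragraph{Model.}
There is a set $A$ of agents and a set $G$ of divisible goods, with $n=|A|+|G|$. Agent $i$ has utility $u_{ij}\ge 0$ per unit of good $j$ and owns $\omega_{ij}\ge 0$ units of it. We normalize $\sum_i\omega_{ij}=1$, and assume that each agent owns something and values something. An \emph{equilibrium} consists of prices $p>0$ and payments $f\ge0$ such that \emph{(i)} $\sum_i f_{ij}=p_j$ for each good $j$; \emph{(ii)} $\sum_j f_{ij}=\sum_j\omega_{ij}p_j$ for each agent $i$; and \emph{(iii)} $f_{ij}>0$ only if $j$ maximizes the bang-per-buck $u_{ij}/p_j$ of agent $i$. The model of \cite{GV} is the case where $\omega$ is the identity matrix. The usual reduction to that case can square the number of agents, and we avoid it.

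\paragraph{Algorithms for the linear exchange market.}
Eaves \cite{Eaves} gave a finite algorithm, and Jain \cite{Jain} and Ye \cite{Ye} gave the first polynomial ones. Duan and Mehlhorn \cite{DM} found a combinatorial algorithm, building on the work of Devanur et al.\ \cite{DPSV} on Fisher markets. It was accelerated by Duan et al.\ \cite{DGM} and extended to arbitrary endowments by Chaudhury and Mehlhorn \cite{CM}. The cutting plane method of Jiang et al.\ \cite{JLSW} takes $O(mn^2\log(nU))$ operations when there are $m$ nonzero utilities, all integers up to $U$. It is randomized and weakly polynomial. Recent work on related models includes fast approximation algorithms for Fisher markets \cite{JLSZ} and strongly polynomial algorithms for Arctic auctions \cite{GTV}.

\subsection{Overview of the algorithm}
Our algorithm runs in $O(n^4\log^4 n)$ time. Its outer framework is that of Garg and V\'egh \cite{GV}, which goes back to Orlin \cite{Orlin93} and V\'egh \cite{Vegh}. Each cycle identifies an edge that has best bang-per-buck in every equilibrium, and we contract this edge. A cycle first \emph{boosts} the prices as far as possible, up to a polynomial factor, while keeping all deficits bounded and using no edge. It then \emph{raises} them by a further polynomial factor, which forces a large payment on some edge. The corresponding steps of \cite{GV} take $O(n^4\log n)$ and $O(n^9\log^2 n)$ time. We replace them by subroutines that take $O(n^3)$ and $O(n^3\log^4 n)$ time.

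The subroutine \textsc{Raise} keeps every deficit below a bound $K=O(n\log n)$. There are fewer nodes than available levels, so the sorted list of deficits has gaps. Given a gap, we move one unit of money across it by changing payments and by raising the prices on one side. This decreases a quadratic potential. Raising prices on one side of a gap, and measuring progress quadratically, are ideas from \cite{DM,DPSV}. Unlike those algorithms, ours computes no balanced flows and no augmenting paths. It makes $O(n^3\log^3 n)$ unit moves.

A direct implementation would spend $O(n^2)$ time on each move. The main new idea is that nodes far from the current gap can be contracted. At level $k$ of a recursion we keep fewer than $2^k$ nodes near the gap, and merge the others into a low and a high block. This network has to be rebuilt, at a cost of about $4^k$, once $2^k$ units have been exchanged with the two blocks. Each of these units lowers the potential by at least $2^k$, which pays for the rebuilding. At the bottom level only two blocks remain, and a move takes constant time.

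For \textsc{Boost}, we follow \cite{GV} in approximating a linear program by a monotone system with two variables per inequality (M2VPI). We use a different system, derived from stationary distributions, in which only $O(n)$ inequalities are inhomogeneous. Such a system can be solved approximately by $O(n)$ runs of Dijkstra's algorithm.

\medskip

Section~\ref{sec:prelim} restates the market as a network. Section~\ref{sec:overall} derives the main theorem from the guarantees of the two subroutines, and Section~\ref{sec:reveal} justifies the contractions. Section~\ref{sec:raise} presents \textsc{Raise}. Section~\ref{sec:boost} presents \textsc{Boost}, using the M2VPI algorithm of Section~\ref{sec:m2vpi}. Section~\ref{sec:conclude} lists open questions, and Appendix~\ref{sec:round} bounds the sizes of the numbers in \textsc{Raise}.

\section{Preliminaries}\label{sec:prelim}
We write $t^+=\max\{t,0\}$ and $b(S)=\sum_{v\in S}b_v$. Inequalities between vectors are coordinatewise. A pair $(i,j)$ \emph{leaves} a set $S$ if $i\in S$ and $j\notin S$, and \emph{enters} $S$ if $i\notin S$ and $j\in S$. We use a class of instances that contains all markets and is closed under contraction.

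\begin{definition}
A \emph{network} consists of a set $V$ of $N$ nodes and, for each ordered pair of distinct nodes, a \emph{rate} $w_{ij}\ge 0$ and a \emph{gain} $\gamma_{ij}\in(0,\infty]$. Pairs of finite gain are \emph{edges}. A price vector $x>0$ is \emph{feasible} if $x_i\le\gamma_{ij}x_j$ for all edges, and an edge is \emph{tight} if equality holds. An \emph{allocation} $(x,f)$ consists of feasible prices and a flow $f\ge0$ that is positive only on tight edges. The \emph{deficit} of node $i$ is
\[
b_i(x,f):=\sum_j (w_{ij}x_i+f_{ij})-\sum_j(w_{ji}x_j+f_{ji}).
\]
An allocation with $b=0$ is an \emph{equilibrium}, and $x$ is then a vector of \emph{equilibrium prices}.
\end{definition}

The deficits sum to zero. In particular, $b\le K$ implies $\|b\|_1\le 2NK$.

\paragraph{The market as a network.}
Let $V=A\cup G$. For an agent $i$ and a good $j$, let $w_{ji}=\omega_{ij}$ and $\gamma_{ij}=1/u_{ij}$. All other rates are $0$ and all other gains are $\infty$. A market equilibrium gives a network equilibrium with $x_j=p_j$ and $x_i=\min_j p_j/u_{ij}$. Conversely, in a network equilibrium each agent has positive income and hence a tight edge. Her tight edges therefore lead to her best bang-per-buck goods, and we obtain a market equilibrium.

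\paragraph{Existence of an equilibrium.}
The \emph{digraph} of a network consists of the edges and the pairs of positive rate.

\begin{lemma}[\cite{Gale,DGV}]\label{lem:exist}
A market whose digraph is strongly connected has an equilibrium.
\end{lemma}

In an equilibrium, $w_{ij}x_i+f_{ij}$ is a circulation. Thus, no equilibrium exists if a pair of positive rate joins two strongly connected components. Otherwise each component is a market of its own. We can solve the components separately and then, in topological order, scale up their prices and flows until all edges between components are feasible. It therefore suffices to consider networks with the following property:
\begin{equation}\label{eq:star}\tag{$\star$}
\mbox{The network has an equilibrium, and its digraph is strongly connected.}
\end{equation}

\paragraph{Quotients.}
Given $x^0>0$ and a partition of $V$ into \emph{blocks}, the \emph{quotient network} has the blocks as its nodes, and for distinct blocks $P,Q$,
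\begin{equation}\label{eq:quotient}
w_{PQ}:=\sum_{i\in P,\,j\in Q}w_{ij}x^0_i,\qquad
\gamma_{PQ}:=\min_{i\in P,\,j\in Q}\gamma_{ij}x^0_j/x^0_i .
\end{equation}
The \emph{lift} of a price vector $y$ of the quotient is given by $x_i=y_Px^0_i$ for $i\in P$. To \emph{contract} an edge $(i,j)$, we take the quotient in which $\{i,j\}$ is the only nontrivial block, $x^0_i=\gamma_{ij}$, and $x^0_v=1$ for $v\ne i$.

\section{The overall algorithm}\label{sec:overall}
This section proves the main result from four statements that are established later.

\begin{theorem}\label{thm:main}
There is a deterministic strongly polynomial algorithm that, given a linear exchange market with $n$ agents and goods and arbitrary endowments, computes an equilibrium or shows that none exists in time $O(n^4\log^4 n)$.
\end{theorem}

\subsection{Revealed edges}
The next two lemmas are network versions of the results on revealed edges in \cite{GV}. They are proved in Section~\ref{sec:reveal}.

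\begin{lemma}\label{lem:reveal}
Assume \eqref{eq:star}. If an allocation $(x,f)$ has $f_{ij}>\sum_v b_v(x,f)^+$, then $(i,j)$ is tight in every equilibrium.
\end{lemma}

\begin{lemma}\label{lem:contract}
Assume \eqref{eq:star}, and let $(i,j)$ be tight in some equilibrium. Then the network obtained by contracting $(i,j)$ satisfies \eqref{eq:star}, and all its equilibrium prices lift to equilibrium prices.
\end{lemma}

\subsection{The algorithm}
For a network with $N\ge2$ nodes, we set
\[
D:=\lceil\log_2(N+1)\rceil,\qquad R_k:=(6k+1)2^k,\qquad K:=2R_D,\qquad \Lambda:=8N^6K .
\]
Thus $N<2^D\le 2N$ and $K=O(N\log N)$.

\begin{theorem}\label{thm:boost}
Assume \eqref{eq:star}. There is a strongly polynomial $O(N^3)$ time algorithm \textsc{Boost} that returns either equilibrium prices, or feasible prices $\hx$ with $b(\hx,0)\le1$ such that $x\le 4N^4\hx$ for all feasible $x$ with $b(x,0)\le 1$.
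\end{theorem}

\begin{theorem}\label{thm:raise}
There is a strongly polynomial $O(N^3\log^4N)$ time algorithm \textsc{Raise} that, given feasible prices $\hx$ with $b(\hx,0)\le1$, returns an allocation $(x,f)$ with $b(x,f)\le K$ and $x_v\ge\Lambda\hx_v$ for some node $v$.
\end{theorem}

\begin{algorithm}[t]
\caption{Exchange Equilibrium}\label{alg:main}
\DontPrintSemicolon
\KwIn{A network satisfying \eqref{eq:star}}
\While{the current network has at least two nodes}{
 $\hx\ot\textsc{Boost}$\tcp*{Theorem~\ref{thm:boost}}
 \lIf{\textsc{Boost} returned equilibrium prices}{leave the loop}
 $(x,f)\ot\textsc{Raise}(\hx)$\tcp*{Theorem~\ref{thm:raise}}
 Contract an edge with the largest flow\tcp*{Lemmas~\ref{lem:reveal} and \ref{lem:contract}}
}
Lift the equilibrium prices (price $1$ if a single node remains) to the input network\;
Find an equilibrium flow for these prices\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
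We apply Algorithm~\ref{alg:main} to each strongly connected component. Consider a cycle, and suppose that \textsc{Raise} returns a flow with all entries at most $NK$. Then $b(x,0)\le K+N^2K$. Applying Theorem~\ref{thm:boost} to $x/(K+N^2K)$ gives
\[
x\le 4N^4K(1+N^2)\,\hx<\Lambda\hx,
\]
contradicting Theorem~\ref{thm:raise}. Hence the largest flow exceeds $NK\ge\sum_v b_v(x,f)^+$. By Lemmas~\ref{lem:reveal} and \ref{lem:contract}, the contraction preserves \eqref{eq:star}, and the final prices lift to equilibrium prices. Given these prices, the flow is found by one maximum flow computation on the tight edges, in $O(n^3)$ time \cite{GT}. There are fewer than $n$ cycles in total, which gives the running time.

Each network in the algorithm is a quotient of the input network. In the corresponding vector $x^0$, every entry is a product of at most $n$ input gains and their inverses, taken along a path of contracted edges. Nothing else is carried from one cycle to the next. Thus, both subroutines always receive inputs of polynomial size.
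\end{proof}

\section{Revealed edges and contraction}\label{sec:reveal}
Both lemmas follow from an inequality for the level sets of a price ratio.

\begin{lemma}\label{lem:level}
Let $(x,f)$ be an allocation with deficits $b$, and let $(x^*,f^*)$ be an equilibrium. Let $r_v=x_v/x^*_v$, $\theta>0$, and $T=\{v: r_v>\theta\}$. Then
\[
b(T)\ge\sum_{(i,j)\text{ leaves }T}\bigl(w_{ij}x_i^*(r_i-\theta)+f_{ij}\bigr).
\]
\end{lemma}
\begin{proof}
An edge $(i,j)$ that is tight for $x^*$ has $r_i\le r_j$, so $f^*$ vanishes on edges leaving $T$. Symmetrically, $f$ vanishes on edges entering $T$. Subtracting $\theta$ times the equation $\sum_{v\in T}b_v(x^*,f^*)=0$ from the definition of $b(T)$ yields
\[
b(T)=\sum_{(i,j)\text{ leaves }T}\bigl(w_{ij}x_i^*(r_i-\theta)+f_{ij}\bigr)
+\sum_{(i,j)\text{ enters }T}\bigl(w_{ij}x_i^*(\theta-r_i)+\theta f^*_{ij}\bigr).
\]
The second sum is nonnegative.
\end{proof}

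\begin{proof}[Proof of Lemma~\ref{lem:reveal}]
The edge $(i,j)$ is tight for $x$. If it is not tight for equilibrium prices $x^*$, then $r_i>r_j$. Lemma~\ref{lem:level} with $\theta=r_j$ gives $f_{ij}\le b(T)\le\sum_v b_v^+$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Let $(x^*,f^*)$ be an equilibrium in which $(i,j)$ is tight. Then $x^*$ is the lift of a vector $y^*$. Adding up $f^*$ over each pair of blocks gives an equilibrium of the contracted network with prices $y^*$. Contraction also preserves strong connectivity, so \eqref{eq:star} holds.

Now let $x$ be the lift of any equilibrium prices of the contracted network, and let $r_v=x_v/x_v^*$. Since $r_i=r_j$, the vector $x$ is feasible. Apply Lemma~\ref{lem:level} to the two equilibria of the contracted network. It shows that no pair of positive rate leaves a level set, so $r_v\le r_{v'}$ whenever $w_{vv'}>0$. The same holds whenever $f^*_{vv'}>0$, because $x$ is feasible. Hence $r$ is nondecreasing along every arc in the support of the circulation $w_{vv'}x^*_v+f^*_{vv'}$. Each such arc lies on a cycle of the support, so $r$ is constant along it. Consequently, $f_{vv'}:=r_vf^*_{vv'}$ is supported on edges that are tight for $x$, and $b_v(x,f)=r_v\,b_v(x^*,f^*)=0$ for all $v$.
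\end{proof}

\section{The \textsc{Raise} subroutine}\label{sec:raise}
This section proves Theorem~\ref{thm:raise}. We start from the allocation $(\hx,0)$, and write $b$ for the deficits of the current allocation. We let
\[
\delta:=\frac1{2NK},\qquad \Phi:=\sum_v (b_v^+)^2 .
\]

\subsection{Transfers}
A \emph{transfer across} $S\subseteq V$ consists of the following steps. An empty minimum and a division by zero are read as $\infty$.
\begin{enumerate}
\item Let $t_1$ be the smaller of $1$ and the total flow on the edges entering $S$. Decrease the flow on these edges by $t_1$ in total. If $t_1=1$, set $\lambda=1$ and stop.
\item Let $\wout$ be the sum of $w_{ij}x_i$, and $\sigma$ the minimum of $\gamma_{ij}x_j/x_i$, over the pairs leaving $S$. Let
\[
\lambda:=\min\{\sigma,\ 1+(1-t_1)/\wout,\ 1+\delta\},\qquad t_2:=(\lambda-1)\wout .
\]
Multiply the prices in $S$, and the flows on the edges inside $S$, by $\lambda$.
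\item If $\lambda=\sigma$, increase the flow on tight edges leaving $S$ by $1-t_1-t_2$ in total.
\end{enumerate}
The changes in Steps 1 and 3 may be distributed arbitrarily among the edges. We let $\tau:=(\lambda-1)/\delta\in[0,1]$.

\begin{lemma}\label{lem:transfer}
Let $b\le K$ and $1\le\theta\le K-1$. Assume that $b_v\le\theta-1$ for $v\in S$ and $b_v\ge\theta+1$ for $v\notin S$, and let $d_v:=|b_v^+-\theta|\ge1$. A transfer across $S$ yields an allocation with deficits $b+a+z$, where:
\begin{enumerate}[(i)]
\item $a\ge0$ on $S$, $a\le0$ outside $S$, $a(V)=0$, and $\|a\|_1\le2$. Moreover, $\|a\|_1=2$ or $\tau=1$.
\item $z=0$ outside $S$, $\|z\|_1\le\tau$, and $z_v\ge0$ whenever $b_v\ge0$.
\item $(\lambda-1)w_{ij}x_i\le2$ for every pair that enters or leaves $S$, where $x$ denotes the old prices.
\item $\Phi$ changes by at most $3K\tau-\sum_v d_v|a_v|$.
\end{enumerate}
\end{lemma}
\begin{proof}
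If $\lambda>1$, then no edge entering or leaving $S$ carries flow after Step 1. Indeed, the entering edges have been emptied, and flow on a leaving edge would give $\sigma=1$. Together with $\lambda\le\sigma$, this shows that the result is an allocation.

Steps 1 and 3 raise deficits in $S$ and lower deficits outside $S$ by equal totals. We include these changes in $a$. Let $\tilde b$ be the deficits after Step 1. Then $\tilde b\le K$, and $\tilde b\ge0$ outside $S$.

Consider Step 2 with $\lambda>1$. The deficits outside $S$ decrease by $t_2$ in total, and we include this change in $a$. For $v\in S$, let $\win_v=\sum_{i\notin S}w_{iv}x_i$, and let $\win$ be the sum of these numbers. The deficit of $v$ changes by $(\lambda-1)(\tilde b_v+\win_v)$, and
\[
\win-\wout=-\tilde b(S)=\tilde b(V\setminus S)\ge0 .
\]
Let $\rho=\wout/\win\in[0,1]$, with $\rho=0$ if $\win=0$. We include $(\lambda-1)\rho\win_v$ in $a_v$; these terms add up to $t_2$. The remainder is $z_v=(\lambda-1)(\tilde b_v+(1-\rho)\win_v)$. Therefore
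\[
\|z\|_1\le(\lambda-1)\Bigl(\sum_{v\in S}|\tilde b_v|+\tilde b(V\setminus S)\Bigr)=(\lambda-1)\|\tilde b\|_1\le\tau ,
\]
and (ii) follows. The three steps contribute a total of $1$ to $a(S)$ unless $\lambda=1+\delta$, and never more. This proves (i). Part (iii) follows from $(\lambda-1)\wout\le(\lambda-1)\win\le t_2+\tau\le2$.

For (iv), we use $((s+t)^+)^2\le (s^+)^2+2s^+t+t^2$. Since $a(V)=0$,
\[
\sum_v b_v^+a_v=\sum_v(b_v^+-\theta)a_v=-\sum_v d_v|a_v| .
\]
Further, $\sum_v b_v^+z_v\le K\tau$, and $\sum_v(a_v+z_v)^2\le\|a\|_1+3\tau$ because $|a_v|,|z_v|\le1$. Hence $\Phi$ changes by at most $(2K+3)\tau-\sum_v(2d_v-1)|a_v|$. This implies (iv).
\end{proof}

We call $\theta$ the \emph{center} of the transfer. After the transfer, the deficits in $S$ are at most $\theta+1$. The other deficits have not increased and are at least $\theta$.

\subsection{Choosing the cuts}
The cuts are chosen by the recursive procedure \textsc{Sweep} in Algorithm~\ref{alg:sweep}. A call $\textsc{Sweep}(k,\theta,L,H)$ has a \emph{level} $k$, a center $\theta$, and disjoint sets $L,H\subseteq V$. The remaining nodes are its \emph{middle nodes}. Its \emph{blocks} are $L$ and $H$, if nonempty, and the middle nodes as singletons. At the start of a call we require:
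\begin{equation}\label{eq:pre}
b\le\theta-R_k\mbox{ on }L,\qquad b\ge\theta+R_k\mbox{ on }H,\qquad |V\setminus(L\cup H)|<2^k .
\end{equation}
The subroutine \textsc{Raise} is the single call $\textsc{Sweep}(D,R_D,\emptyset,\emptyset)$.

During a call, all prices in a block change by a common factor. Let $y_L$ be this factor for $L$, and let $b^0$ be the deficits at the start of the call. For $0<k<D$, the stopping rule uses the quantity
\[
\Gamma:=\bigl(b(L)-b^0(L)\bigr)+\bigl(b^0(H)-b(H)\bigr)+\frac2\delta(y_L-1).
\]

\begin{algorithm}[t]
\caption{\textsc{Sweep}$(k,\theta,L,H)$}\label{alg:sweep}
\DontPrintSemicolon
\lIf{$k=0$}{make a transfer across $L$ and return}
\Repeat{($k<D$ and $\Gamma\ge2^{k+1}$) or ($k=D$ and $x_v\ge\Lambda\hx_v$ for some $v$)}{
 Choose $\theta'\in\{\theta-R_{k-1},\theta+R_{k-1}\}$ so that fewer than $2^{k-1}$ middle nodes $v$ have $|b_v-\theta'|<R_{k-1}$\;
 $L'\ot L\cup\{v\mbox{ middle}: b_v\le\theta'-R_{k-1}\}$\;
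 $H'\ot H\cup\{v\mbox{ middle}: b_v\ge\theta'+R_{k-1}\}$\;
 $\textsc{Sweep}(k-1,\theta',L',H')$\;
 \textsc{Round}\tcp*{Lemma~\ref{lem:round}}
}
\end{algorithm}

A suitable $\theta'$ exists because the two open intervals in question are disjoint. Since $R_k=2R_{k-1}+6\cdot2^k$, the interval $[\theta'-R_{k-1},\theta'+R_{k-1}]$ is contained in
\begin{equation}\label{eq:J}
J:=[\,\theta-R_k+6\cdot2^k,\ \theta+R_k-6\cdot2^k\,].
\end{equation}
Thus, the intervals $[\theta-R_k,\theta+R_k]$ of nested calls are nested inside $[0,K]$. All transfers within a call of level $k\ge1$ have their centers in $J$. In particular, every center lies in $[6,K-6]$. Some node has deficit at most $0$, so $L\ne\emptyset$ below level $D$.

The only purpose of \textsc{Round} is to keep the numbers short. Let $M$ be an integer of order $NK^2\log^2N$ with a sufficiently large constant factor, and let $\varepsilon:=\delta/(8M)$.

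\begin{lemma}\label{lem:round}
\textsc{Round} can be implemented so that each of its first $M$ executions has the following properties. In a call of level $k$, it takes $O(4^k\log N)$ time and returns an allocation. It multiplies the prices in each block by a common factor in $[1,1+\varepsilon]$, and changes $b$ by at most $\varepsilon$ in the $\ell_1$-norm. Moreover, all numbers in the implementation of Section~\ref{sec:impl} have polynomial size.
\end{lemma}

The proof is in Appendix~\ref{sec:round}. The next two lemmas concern any initial part of the run with at most $M$ executions of \textsc{Round}, and use Lemma~\ref{lem:round} only for those executions. Together these change $b$ by at most $\delta/8\le 1/8$, and multiply each price by at most $e^{\delta/8}$.

For a call of level $k<D$, let $X$ be the sum of $\sum_{v\in L\cup H}|a_v|$, and $Z$ the sum of $\tau$, over the transfers made so far within the call.

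\begin{lemma}\label{lem:inv}
We always have $b\le K$, every call satisfies \eqref{eq:pre}, and every transfer satisfies the hypotheses of Lemma~\ref{lem:transfer}. For a call of level $k<D$:
\begin{enumerate}[(i)]
\item $X+Z\le5\cdot2^k-1$ throughout the call;
\item $d_v\ge2^k$ for all $v\in L\cup H$ in every transfer within the call;
\item $X+5Z\ge2^k$ when the call ends.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on time. A transfer leaves each deficit either at most $K-5$ or no larger than before. Initially $b\le1$, so $b\le K$ holds despite the rounding. At level $0$ there are no middle nodes and $R_0=1$. Hence \eqref{eq:pre} gives the remaining hypotheses of Lemma~\ref{lem:transfer}. That lemma gives $X+Z\le3$, as well as (ii) and (iii) for $k=0$.

Let $0<k<D$. Every transfer within the call is across a set that contains $L$ and is disjoint from $H$. By Lemma~\ref{lem:transfer}, the sum of the first two terms of $\Gamma$ differs from $X$ by at most $Z+1/8$. Also,
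\[
1+\delta Z\le y_L\le e^{\delta Z+\delta/8}.
\]
The lower bound on $y_L$ gives $\Gamma\ge X+Z-1$. So $X+Z\le2^{k+1}+1$ whenever a child call starts. Since $L\cup H\subseteq L'\cup H'$, the child adds at most its own value of $X+Z$. By induction on $k$, starting from the value $3$ at level $0$, we get $X+Z\le2^{k+2}+k-1$. This proves (i).

By (i), the deficit of a node in $L\cup H$ changes by at most $5\cdot2^k$ during the call. By \eqref{eq:pre} and \eqref{eq:J}, we then have $b_v^+\le\min J-2^k$ on $L$ and $b_v\ge\max J+2^k$ on $H$. This proves (ii), and shows that every child satisfies \eqref{eq:pre}. For children of the top call, \eqref{eq:pre} holds by construction.

Finally, $Z\le K$ by (i), so $\delta Z+\delta/8\le1$ and $y_L-1\le2\delta Z+\delta/4$. Therefore $\Gamma\le X+5Z+1$, and the stopping rule gives (iii).
\end{proof}

Let $\Ztot$ be the sum of $\tau$, and $E$ the sum of $\sum_v d_v|a_v|$, over all transfers so far.

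\begin{lemma}\label{lem:budget}
The product $\Pi$ of all factors $\lambda$ is at most $2\Lambda$, and $\hx\le x\le4\Lambda\hx$. Further, $\Ztot=O(NK\log N)$, and both $E$ and the number of transfers are $O(NK^2\log N)$. The constants do not depend on $M$.
\end{lemma}
\begin{proof}
At any moment, choose a node $v$ with $b_v\le0$. We claim that $v$ belonged to $S$ in every transfer so far. Otherwise its deficit was at least $6$ after some transfer. Each later transfer either has $v\notin S$ and leaves $b_v\ge6$, or has $v\in S$ and does not decrease a nonnegative $b_v$. Rounding subtracts at most $1/8$ in total. So $b_v$ would still be positive, which proves the claim.

Hence $\Pi\le x_v/\hx_v$. By the stopping rule at level $D$, we have $\Pi<\Lambda$ whenever a call of level $D-1$ starts. That call multiplies $\Pi$ by at most $e^{\delta Z}\le e^{\delta K}\le2$. This gives the bounds on $\Pi$ and $x$. Since $\lambda-1\le2\ln\lambda$, we get $\Ztot\le(2/\delta)\ln(2\Lambda)=O(NK\log N)$.

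Initially $\Phi\le N$, and all roundings together increase $\Phi$ by at most $K$. As $\Phi\ge0$, Lemma~\ref{lem:transfer}(iv) yields $E\le N+K+3K\Ztot$. By Lemma~\ref{lem:transfer}(i), every transfer contributes at least $1$ to $E+\Ztot$.
\end{proof}

Every execution of \textsc{Round} follows a child call, which contains at least one transfer. Each transfer lies in one call per level. The number of executions of \textsc{Round} is thus at most $D$ times the number of transfers, which is less than $M$ by the choice of $M$. Consequently, \textsc{Raise} terminates, and both lemmas hold for the entire run.

\subsection{Implementation and running time}\label{sec:impl}
Consider a call that starts from the allocation $(x^0,f^0)$. It stores only the quotient network \eqref{eq:quotient} defined by $x^0$ and its blocks, and an allocation $(y,g)$ of this quotient. Initially $y=1$, and $g_{PQ}$ is the total flow from $P$ to $Q$. The pair $(y,g)$ represents the allocation
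\[
x_i=y_Px^0_i\quad(i\in P),\qquad
f_{ij}=\begin{cases} y_Pf^0_{ij}&\mbox{if }i,j\in P,\\ s_{ij}\,g_{PQ}&\mbox{if }i\in P,\ j\in Q\ne P.\end{cases}
\]
The \emph{shares} $s_{ij}\ge0$ are fixed during the call. They sum to $1$ over $P\times Q$, and are positive only on pairs that attain the minimum defining $\gamma_{PQ}$. The deficit of a block $P$ in the quotient equals $b(P)$. Thus $\Gamma$ and the deficits of the middle nodes can be computed from the stored data.

The shares are not stored explicitly. At level $D$ they all equal $1$, and those of a child are defined from those of its parent as follows. Each block of the child is a union of blocks of the parent. Fix distinct blocks $P',Q'$ of the child, and consider the parent's pairs $(P,Q)$ with $P\subseteq P'$ and $Q\subseteq Q'$.
\begin{itemize}
\item If these pairs carry flow when the child starts, then the child's flow from $P'$ to $Q'$ is always divided among them in the initial proportions. Pairs that carry flow are tight, so they attain the minimum defining $\gamma_{P'Q'}$.
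\item Otherwise, all of this flow is assigned to one pair that attains the minimum.
\end{itemize}
Within each pair $(P,Q)$, the parent's shares apply.

The child's network is the quotient of the parent's network at the prices $y$. When the child returns $(y',g')$, the parent multiplies $y_P$ by $y'_{P'}$ for $P\subseteq P'$, multiplies $g_{PQ}$ by $y'_{P'}$ for $P,Q\subseteq P'$, and divides each $g'_{P'Q'}$ as above. It then represents the same allocation as the child. A call of level $k$ has at most $2^k+1$ blocks, so one iteration takes $O(4^k)$ time apart from the child call and \textsc{Round}.

At level $0$ the only blocks are $L$ and possibly $H$. A transfer across $L$ in this quotient takes $O(1)$ time. By the properties of the shares, it is a transfer across $L$ for the represented allocation.

\begin{proof}[Proof of Theorem~\ref{thm:raise}]
The output has the required properties by Lemma~\ref{lem:inv} and the stopping rule. The sizes are bounded by Lemma~\ref{lem:round}. For the running time, we charge each iteration to its child call. A call of level $k<D$ is then charged $O(4^k\log N)$.

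Let $c_k$ be the number of calls of level $k$, and $X_k$ the sum of their final values of $X$. By Lemma~\ref{lem:inv}(iii), $2^kc_k\le X_k+5\Ztot$. Fix a transfer and a node $v$. By Lemma~\ref{lem:inv}(ii), the term $|a_v|$ is counted in $X_k$ only if $2^k\le d_v$. The sum of $2^k$ over these levels is at most $2d_v$, and hence $\sum_k2^kX_k\le2E$. By Lemma~\ref{lem:budget},
\[
\sum_{k<D}4^kc_k\le\sum_{k<D}2^k(X_k+5\Ztot)\le2E+5\cdot2^D\Ztot=O(NK^2\log N).
\]
The total time is $O(NK^2\log^2N)=O(N^3\log^4N)$.
\end{proof}

\section{The \textsc{Boost} subroutine}\label{sec:boost}
We replace the constraints $b(x,0)\le1$ by $O(N)$ inequalities with two variables each, and then apply the following result. Its proof is in Section~\ref{sec:m2vpi}.

\begin{theorem}\label{thm:m2vpi}
Consider a system in $N$ variables $y\ge0$ with two kinds of constraints:
\begin{itemize}
\item homogeneous constraints $y_i\le\alpha y_j$ with $\alpha>0$, at most one for each ordered pair, which have a common positive solution;
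\item $\ell$ constraints $y_i\le\alpha y_j+\beta$ with $\alpha\ge0$ and $\beta>0$, where $i=j$ is allowed.
\end{itemize}
In strongly polynomial time $O(N^3+\ell(N^2+\ell))$, we can find either a nonzero solution of the system with every $\beta$ replaced by $0$, or a positive solution $y$ such that $y^*\le2Ny$ for every solution $y^*$.
\end{theorem}

\subsection{A reference circulation}
Regard the rates as a continuous-time Markov chain. A \emph{closed class} is a strongly connected component of the pairs of positive rate that no such pair leaves. Let $V_0$ be the set of nodes outside the closed classes. We choose $\pi>0$ such that
\begin{align*}
\textstyle\sum_{j}w_{ij}\pi_i-\sum_{j\in C}w_{ji}\pi_j&=0&&\mbox{for each closed class $C$ and $i\in C$},\\
\textstyle\sum_{j}w_{ij}\pi_i-\sum_{j\in V_0}w_{ji}\pi_j&=1&&\mbox{for }i\in V_0 .
\end{align*}
On a closed class, $\pi$ is the stationary distribution. On $V_0$, the number $\pi_i$ is the expected time spent at $i$, summed over all starting nodes in $V_0$. Thus $\pi$ exists, and Gaussian elimination finds it in strongly polynomial time $O(N^3)$ \cite{Edmonds}.

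Add a new node $o$. Let $Y_{ij}=w_{ij}\pi_i$ if $i$ and $j$ lie in the same closed class or both lie in $V_0$. For $i\in V_0$, let $Y_{oi}=1$ and $Y_{io}=\sum_{j\notin V_0}w_{ij}\pi_i$. All other entries are $0$. By the choice of $\pi$, $Y$ is a circulation on $V\cup\{o\}$.

\begin{lemma}\label{lem:lip}
Let $x\ge0$, $y_i=x_i/\pi_i$ for $i\in V$, and $y_o=0$.
\begin{enumerate}[(i)]
\item If $b(x,0)\le1$, then $Y_{ij}|y_i-y_j|\le2N$ for all $i,j\in V\cup\{o\}$.
\item If $Y_{ij}|y_i-y_j|\le\kappa$ for all $i,j\in V\cup\{o\}$, then $b(x,0)\le\kappa N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $b=b(x,0)$. Let $\Delta_v$ be the net outflow at $v$ of the flow $Y_{ij}y_i$. Since $Y$ is a circulation, $\Delta_v=\sum_iY_{iv}(y_v-y_i)$. We have $\Delta_o\le0$, $\Delta_v=b_v$ for $v\in V_0$, and
\begin{equation}\label{eq:Delta}
\Delta_v=b_v+\sum_{i\in V_0}w_{iv}x_i\qquad\mbox{for }v\in V\setminus V_0 .
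\end{equation}
Thus $b_v\le\Delta_v$ on $V$, which gives (ii).

For (i), the sums in \eqref{eq:Delta} add up to $b(V_0)\le N$. Hence $\sum_v\Delta_v^+\le2N$. Consider a pair $(i,j)$ with $y_i\ne y_j$. Let $T=\{v:y_v>y_j\}$ if $y_i>y_j$, and $T=\{v:y_v\ge y_j\}$ otherwise. The pair $(i,j)$ leaves or enters $T$. As $Y$ is a circulation,
\[
\Delta(T)=\sum_{(v,v')\text{ leaves }T}Y_{vv'}(y_v-y_j)+\sum_{(v,v')\text{ enters }T}Y_{vv'}(y_j-y_v).
\]
All terms are nonnegative, and one of them is $Y_{ij}|y_i-y_j|$.
\end{proof}

\subsection{Constructing the approximate system}
\begin{proof}[Proof of Theorem~\ref{thm:boost}]
Give each unordered pair $\{i,j\}\subseteq V\cup\{o\}$ the weight $\bar Y_{ij}=\max\{Y_{ij},Y_{ji}\}$. Let $F$ be a maximum weight spanning forest of the pairs of positive weight. With $y_o=0$, consider the system
\begin{equation}\label{eq:system}
\pi_iy_i\le\gamma_{ij}\pi_jy_j\quad\mbox{for all edges }(i,j),\qquad
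|y_i-y_j|\le1/\bar Y_{ij}\quad\mbox{for }\{i,j\}\in F,\qquad y\ge0 .
\end{equation}
By \eqref{eq:star}, the homogeneous constraints have a positive solution. There are at most $2N$ other constraints; those involving $o$ have $\alpha=0$. So Theorem~\ref{thm:m2vpi} applies and takes $O(N^3)$ time.

Every pair of positive weight is joined in $F$ by a path of at most $N$ pairs, each of at least that weight. Thus every solution of \eqref{eq:system} has $Y_{ij}|y_i-y_j|\le N$ for all $i,j$.

Suppose we obtain a positive solution $y$, and let $\hx_i=\pi_iy_i/N^2$. Then $\hx$ is feasible, and $b(\hx,0)\le1$ by Lemma~\ref{lem:lip}(ii). If $x$ is feasible with $b(x,0)\le1$, then $y^*_i=x_i/(2N\pi_i)$ solves \eqref{eq:system} by Lemma~\ref{lem:lip}(i). Hence $y^*\le2Ny$, that is, $x\le4N^4\hx$.

Otherwise we obtain $y\ne0$ that satisfies the homogeneous constraints and has $y_i=y_j$ for $\{i,j\}\in F$. Let $x_i=\pi_iy_i$. Lemma~\ref{lem:lip}(ii) with $\kappa=0$ gives $b(x,0)\le0$, and so $b(x,0)=0$. If $x_i>0$, then $x_j>0$ for every edge $(i,j)$. The same holds whenever $w_{ij}>0$, since $b_j=0$. By strong connectivity $x>0$, and $(x,0)$ is an equilibrium.
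\end{proof}

\section{Approximating M2VPI systems}\label{sec:m2vpi}
As in the classical algorithms for such systems \cite{AS,HN}, we derive upper bounds from cycles of constraints. Because an approximation suffices, each inhomogeneous constraint needs to be handled only once.

\begin{proof}[Proof of Theorem~\ref{thm:m2vpi}]
For each inhomogeneous constraint we keep a parameter $\mu\in[0,1]$, and split the constraint into
\[
(1-\mu)y_i\le\alpha y_j\qquad\mbox{and}\qquad\mu y_i\le\beta .
\]
The sum of these is the original constraint. The first inequality is an \emph{arc} from $i$ to $j$ if $\mu<1$, and the second is a \emph{cap} at $i$ if $\mu>0$. Homogeneous constraints are also arcs. Initially each inhomogeneous constraint is \emph{open} and has $\mu=1$. Each iteration but the last \emph{closes} one constraint and fixes its $\mu$ permanently.

We maintain a positive solution $y$ of the split system, and it never decreases. To initialize it, we solve the homogeneous constraints by the multiplicative Bellman--Ford algorithm in $O(N^3)$ time, and scale the result down to satisfy the caps.

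An iteration first finds the set $W$ of nodes from which no cap can be reached along arcs. Every inhomogeneous constraint with $i\in W$ has $\mu=0$ and $j\in W$, and no arc leaves $W$. If $W\ne\emptyset$, we set $y$ to zero outside $W$ and return it as the first outcome.

Otherwise we replace $y$ by the pointwise maximal solution of the split system. This is a multiplicative shortest path problem for which the old $y$ is a feasible potential. Dijkstra's algorithm solves it in $O(N^2+\ell)$ time. It also selects a tight arc or cap at each node, such that the selected arcs form a forest whose roots have selected caps. Call a root \emph{open} if its cap belongs to an open constraint, in which case $y_i=\beta$. Call the other roots \emph{terminal}.

\medskip\noindent{\bf Case 1: some open root has $\alpha y_j\ge\beta$.} We close its constraint with $\mu=0$. The vector $y$ still solves the split system.

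\medskip
Assume that Case 1 does not apply. For a nonterminal node $i$, let $y_i\le\alpha y_j+\beta$ be the original constraint behind its selection, with $\beta=0$ if it is homogeneous. We let $i$ \emph{point to} $j$, and set $\rho_i=\alpha y_j/y_i$. Then $\rho_i\le1$, strictly so for open roots. Also $\beta\le y_i$: for a closed constraint, $y_i=\beta$ held when it was closed, and $y$ has not decreased. Hence, for every solution $y^*$ of the original system, the ratios $z_v=y^*_v/y_v$ satisfy
\begin{equation}\label{eq:ratio}
z_i\le\rho_iz_j+1 .
\end{equation}

\noindent{\bf Case 2: the pointers contain a cycle.} The cycle contains an open root $i$, since the selected arcs are acyclic. Let $\rho$ be the product of the $\rho_v$ along the cycle. It equals the product of the coefficients $\alpha$ along the cycle, and $\rho\le\rho_i<1$. We close the constraint of $i$ with $\mu=1-\rho$. The vector $y$ still solves the split system, since $\rho y_i\le\alpha y_j$ and $y_i=\beta$. Applying \eqref{eq:ratio} around the cycle gives $z_i\le\rho z_i+N$. Therefore every solution $y^*$ satisfies
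\begin{equation}\label{eq:cap}
y_i^*\le N\beta/\mu .
\end{equation}

\noindent{\bf Case 3: the pointers are acyclic.} We return $y$. A terminal node $i$ has $y_i=\beta/\mu$ for a constraint closed in Case 2, so $z_i\le N$ by \eqref{eq:cap}. Every node reaches a terminal node along fewer than $N$ pointers. By \eqref{eq:ratio}, $z\le2N$.

\medskip
There are at most $\ell+1$ iterations. Each nonzero $\mu$ is $1$ or is one minus a product of at most $N$ input coefficients. Each computed value of $y$ is a product along a path of the split system. Hence all numbers have polynomial size.
\end{proof}

\section{Conclusions}\label{sec:conclude}
We have shown that linear exchange markets with arbitrary endowments can be solved in strongly polynomial time $O(n^4\log^4n)$. On dense instances, this matches Orlin's bound for Fisher markets up to logarithmic factors. Unlike his algorithm, ours does not benefit from sparse utilities.

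We do not claim that the exponent $4$ is optimal. A natural target is $n^3$ up to logarithmic factors, the running time of the Hungarian method for the assignment problem. We have not been able to reach it. Our algorithm starts afresh after every contraction, and may spend nearly cubic time to reveal a single edge. For minimum-cost flows, Orlin \cite{Orlin93} avoids this by charging each augmentation to a node that will soon be contracted. In an exchange market, a price increase disturbs the balance of nodes that need not be close to contraction, and a different charging argument appears necessary.

\appendix
\section{Proof of Lemma~\ref{lem:round}}\label{sec:round}
Rounding the prices one by one could destroy tight edges and create large deficits. We instead round bounds on price ratios, and recover the prices by a shortest path computation. Olver and V\'egh \cite{OV} use a related device to bound label sizes for generalized flows.

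We argue by induction on the executions of \textsc{Round}, so Lemmas~\ref{lem:inv} and \ref{lem:budget} hold up to the current moment. Each transfer is followed by an execution of \textsc{Round}, so there have been at most $M$ transfers. Let
\[
q_i:=x_i/\hx_i\in[1,4\Lambda],\qquad c_{ij}:=1+w_{ij}\hx_i+w_{ji}\hx_j,\qquad\eta:=\frac{\varepsilon}{40N^2\Lambda^2}.
\]
Each call stores a \emph{representative} node of every block. For every pair of distinct blocks $P,Q$, it also stores a \emph{witness} $(i,j)\in P\times Q$ that maximizes $c_{ij}$. The values of $q$ at these nodes are stored as of the start of the call, and their current values follow from $y$. A child obtains these data from its parent within the time needed to form its quotient.

\paragraph{The procedure.}
We look for block multipliers $\xi$, and write $\xi_i=\xi_P$ for $i\in P$. Let $\xi$ be the pointwise maximal vector satisfying the following constraints.
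\begin{enumerate}[(a)]
\item $\xi_Py_P\le\gamma_{PQ}\,\xi_Qy_Q$ for all edges $(P,Q)$ of the quotient.
\item $\xi_Q\le\xi_P$ whenever $g_{PQ}>0$.
\item $\xi_iq_i/(\xi_jq_j)\le1+h\eta/c_{ij}$ for each witness $(i,j)$.
\item $\xi_iq_i\le h\eta$ for each representative $i$.
\end{enumerate}
In each constraint of type (c) or (d), $h$ is the smallest integer for which $\xi=1$ satisfies it. Thus $\xi=1$ is feasible, and Dijkstra's algorithm finds $\xi\ge1$ in $O(4^k)$ time. We multiply $y_P$ and $g_{PQ}$ by $\xi_P$, and then round each $g_{PQ}$ down to a multiple of $\eta$. By (a) and (b), we have $\xi_P=\xi_Q$ whenever $g_{PQ}>0$, and the result is an allocation.

\paragraph{The error.}
By (d), $\xi\le1+\eta\le1+\varepsilon$. By (c) and the choice of the witnesses, all nodes $i,j$ satisfy
\begin{equation}\label{eq:xi}
\xi_i/\xi_j\le1+4\Lambda\eta/c_{ij},\qquad\mbox{and hence}\qquad|\xi_i-\xi_j|\le8\Lambda\eta/c_{ij}.
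\end{equation}
Before the flows are rounded down, the new deficit of $v$ is
\[
\xi_vb_v+\sum_i(w_{iv}x_i+f_{iv})(\xi_v-\xi_i).
\]
The terms involving $f$ vanish, and $w_{iv}x_i\le4\Lambda c_{iv}$. Rounding the flows changes $b$ by at most $2N^2\eta$ more. In total, $b$ changes by at most $(2NK+32N^2\Lambda^2+2N^2)\eta\le\varepsilon$ in the $\ell_1$-norm.

\paragraph{The running time.}
It suffices to show that all integers to be found are bounded by a polynomial in $N$. Each can then be found by binary search in $O(\log N)$ operations, and there are $O(4^k)$ of them.

For (d), we use $q_i\le4\Lambda$. The total flow is at most $4\Lambda M$, since each transfer adds at most one unit and the scaling factors have product at most $4\Lambda$. For (c), consider $c_{ij}\ln(q_i/q_j)$, which is initially $0$. A transfer that separates $i$ from $j$ changes it by at most $(\lambda-1)c_{ij}\le5$, by Lemma~\ref{lem:transfer}(iii) and $\hx\le x$. Other transfers do not change it. An earlier execution of \textsc{Round} changes it by at most $1$, by \eqref{eq:xi}. Therefore $c_{ij}|\ln(q_i/q_j)|\le6M$. Since $q_i/q_j\le4\Lambda$, we obtain $c_{ij}|q_i/q_j-1|\le24\Lambda M$, as required.

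\paragraph{Encoding length.}
Write the constraints in terms of the new prices $x'_i=\xi_ix_i$. Each takes the form $x'_i\le\kappa x'_j$ or $x'_i\le\kappa$ for nodes $i,j\in V$. In (a) and (b), $\kappa$ is a gain or the inverse of a gain. In (c) and (d), it is a fixed expression in $\hx$, $w$, $\eta$ and $h$. So all these numbers $\kappa$ have size at most some $s$ that is polynomial in the size of the input of \textsc{Raise}.

Each $x'_v$ is determined by a path of tight constraints that visits each block at most once and ends in a constraint of type (d). Thus $x'_v$ is a product of at most $N$ numbers $\kappa$ and, for each block on the path, one ratio $x'_i/x'_j$ within that block. This ratio is $1$ for a singleton. For $L$ and $H$ it equals $x^0_i/x^0_j$, where $x^0$ denotes the prices at the start of the call. If the entries of $x^0$ have size at most $s_0$, then those of $x'$ have size at most $4s_0+Ns$. This bound does not depend on the number of earlier iterations of the call.

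Every child starts either from $x^0$ or from an output of its parent's \textsc{Round}. By induction over the levels, all starting prices and all rounded prices have size $O(4^DNs)=O(N^3s)$. The only other prices arise by applying a single transfer to starting prices.

At the start of every call and after every execution of \textsc{Round}, the stored flows are multiples of $\eta$ bounded by $4\Lambda M$, and so have size $O(\log N)$. Every other number in the algorithm is obtained from these prices and flows, the input, and the numbers $\kappa$ by a formula of polynomial length. Hence all numbers have polynomial size. \qed

\end{document}
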